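\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\def\bR{\mathbb{R}}
\def\cR{\mathcal{R}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cE{\mathcal{E}}
\def\tM{\widetilde{M}}
\def\tm{\widetilde{m}}

\title[Entropy rigidity in rank one]{Entropy rigidity for geodesic flows\\ of rank one manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if the Liouville measure of a closed nonpositively curved manifold has maximal entropy, then the metric is flat or its geodesic flow is Anosov. This proves Katok's entropy conjecture, in every dimension, for all nonpositively curved metrics that are not uniformly hyperbolic. More generally, a rank one geodesic flow is Anosov if and only if the regular part of the Liouville measure is the unique equilibrium state of some H\"older potential. We derive consequences for the geometric pressure and for the Lyapunov exponents of closed geodesics.
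\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$ and nonpositive sectional curvature, and let $(g^t)_{t\in\bR}$ be its geodesic flow on $T^1M$. This paper concerns the place of the Liouville measure in the thermodynamic formalism of this flow.

The \emph{pressure} of a continuous potential $\varphi\colon T^1M\to\bR$ is
\[
 P(\varphi)=\sup_{\nu\in\cM}\Big(h(\nu)+\int\varphi\,d\nu\Big),
\]
where $\cM$ is the set of flow-invariant probability measures and $h(\nu)$ is the entropy of $g^1$. A measure attaining the supremum is an \emph{equilibrium state}. We write $h_{top}=P(0)$ for the topological entropy and $m$ for the normalized Liouville measure.

In negative curvature the flow is Anosov. The measure of maximal entropy and the Liouville measure are then the unique equilibrium states of two H\"older potentials, namely $0$ and the geometric potential $\varphi^{(u)}$ \cite{BR}. Katok \cite{Kat} conjectured that $h(m)=h_{top}$ only for locally symmetric metrics. He proved this for surfaces of higher genus, by an argument that also covers nonpositive curvature. Flaminio \cite{Fla} and Humbert \cite{Hum} obtained local results near symmetric metrics. A recent preprint of OpenAI \cite{OAI} proves the conjecture for $n\ge3$ when all sectional curvatures are strictly negative.

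Here the curvature may vanish. The \emph{higher rank set} $\cH\subset T^1M$ consists of the vectors whose geodesic carries a nonzero parallel orthogonal Jacobi field. Its complement $\cR$ is the \emph{regular set}, and $M$ has \emph{rank one} if $\cR\ne\emptyset$. The flow is Anosov exactly when $\cH=\emptyset$ \cite{Ebe73}. In rank one, Knieper \cite{Kni} proved that there is a unique measure of maximal entropy $\mu_0$. Gelfert and Schapira \cite{GS} compared the various notions of pressure, as a step towards understanding equilibrium states. Burns, Climenhaga, Fisher and Thompson \cite{BCFT} then showed that a H\"older potential has a unique equilibrium state whenever it has a \emph{pressure gap}, that is,
\begin{equation}\label{gap}
 P(\varphi,\cH)<P(\varphi).
\end{equation}
Here $P(\varphi,\cH)$ is the pressure of the flow restricted to $\cH$, taken to be $-\infty$ if $\cH=\emptyset$.

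These results do not say whether $\mu_0$ can equal $m$ when $\cH\neq\emptyset$ and $n\ge3$. The equality $h(m)=h_{top}$ prescribes only the \emph{sum} of the positive Lyapunov exponents, which leaves room for zero exponents. Moreover, the Liv\v{s}ic theorem, on which the negatively curved case rests, is not available for $\varphi^{(u)}$ across $\cH$. Rigidity was known under the stronger assumption that horospheres have constant mean curvature \cite{Zim}, and for related entropies of Brownian motion \cite{LS}. Our first result removes the nonuniformly hyperbolic case altogether.

\begin{theorem}\label{thm:entropy}
Let $M$ be a closed manifold of nonpositive curvature. If $h(m)=h_{top}$, then $M$ is flat or its geodesic flow is Anosov. If $M$ has rank one and $\cH\ne\emptyset$, then $\mu_0$ and $m$ are mutually singular.
\end{theorem}

\begin{corollary}\label{cor:katok}
Let $M$ be a closed manifold of nonpositive curvature.
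\begin{enumerate}
\item If $\pi_1(M)$ is not Gromov hyperbolic, then $h(m)=h_{top}$ if and only if $M$ is flat.
\item If $h(m)=h_{top}$ and $M$ is not locally symmetric, then $n\ge3$, the flow is Anosov, and some sectional curvature vanishes.
\end{enumerate}
\end{corollary}

Item (2) uses \cite{Kat} and \cite{OAI}, and it describes the one case in which we fall short of Katok's conjecture in nonpositive curvature. Anosov metrics with a plane of zero curvature are not covered by the statement in \cite{OAI}. Its outline suggests that the method may apply to them, but we have not verified this and do not claim it. No other result of the present paper depends on \cite{OAI}.

Theorem~\ref{thm:entropy} comes from a statement about all H\"older potentials. In rank one, let $\tm$ be the normalized restriction of $m$ to $\cR$. The equality $\tm=m$ was recently proved for surfaces and announced in all dimensions \cite{RRW}; we do not need it.

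\begin{theorem}\label{thm:main}
For a closed rank one manifold, the following are equivalent.
\begin{enumerate}
\item[(i)] The geodesic flow is Anosov.
\item[(ii)] There is a H\"older potential whose only equilibrium state is $\tm$.
\item[(iii)] There is a H\"older potential satisfying \eqref{gap} whose equilibrium state is not singular with respect to $m$.
\end{enumerate}
\end{theorem}

So a single higher rank geodesic makes every H\"older equilibrium state constructed in \cite{BCFT} singular. Neither the H\"older condition nor the pressure gap can be dropped (Remark~\ref{rem:sharp}).

Our last result concerns Lyapunov exponents. Let $\chi^+(\nu)$ be the $\nu$-average of the sum of the positive exponents, and let $\chi^+(\beta)$ be this sum for a closed orbit $\beta$. Let $\Pi_\cR(T-1,T)$ be the set of primitive regular closed orbits with period in $[T-1,T)$. Its exponential growth rate is $h_{top}$ \cite{Kni}.

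\begin{theorem}\label{thm:exponents}
Let $M$ be a closed rank one manifold with $\cH\ne\emptyset$.
\begin{enumerate}
\item The function $\beta\mapsto\chi^+(\beta)$ is not constant on regular closed orbits.
\item The function $q\mapsto P(q\varphi^{(u)})$ is strictly convex on every interval on which $q\varphi^{(u)}$ satisfies \eqref{gap}, and in particular near $q=0$.
\item We have $h(\tm)<h_{top}<\chi^+(\mu_0)$, and there is $\varepsilon>0$ such that
\[
 \limsup_{T\to\infty}\frac1T\log\#\{\beta\in\Pi_\cR(T-1,T):\chi^+(\beta)\le h_{top}+\varepsilon\}<h_{top}.
\]
\end{enumerate}
\end{theorem}

For surfaces, the large deviation estimate of \cite{GS}, applied to the zero potential, allows one to discard closed orbits with exponent below $h_{top}-\varepsilon$. Item (3) holds in all dimensions and moves the threshold above $h_{top}$.

The proof of Theorem~\ref{thm:main} studies a determinant $D$ that measures the angle between the stable and unstable bundles and vanishes exactly on $\cH$. Suppose that $\tm$ is the equilibrium state of a H\"older potential with a pressure gap. Then, on homoclinic orbits, $\log D$ is the difference of a function that varies slowly with the future and a function that varies slowly with the past. Large deviations provide two pasts and two futures, all exponentially close to one higher rank vector, which leave it at very different times. The cross ratio of $D$ on the four resulting geodesics must then be close to $1$, while the Riccati equation shows that it is close to $0$.

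The determinant $D$ is the main tool in the case of constant horospherical mean curvature \cite{Zim}. Written as a pairing of two volume forms, it is also the starting point of \cite{OAI}, whose strategy suggested to us varying past and future independently. Riccati estimates along stable leaves, in the spirit of Lemma~\ref{lem:riccati}, appear in \cite{GW} and \cite{BCFT}.

Section~\ref{sec:geom} contains the geometric estimates and Section~\ref{sec:pressure} the thermodynamic ones. We prove Theorem~\ref{thm:main} in Section~\ref{sec:homoclinic}, Theorem~\ref{thm:entropy} in Section~\ref{sec:rigidity}, and Theorem~\ref{thm:exponents} in Section~\ref{sec:exponents}.

\section{Geometric preliminaries}\label{sec:geom}

The facts recalled without proof in this section can be found in \cite{Bal,Ebe01,HI}.

\subsection{Horospheres and the Riccati equation}

Let $\tM$ be the universal cover, $\partial\tM$ its ideal boundary and $\pi$ the footpoint projection. Functions and subsets of $T^1M$ are lifted to $T^1\tM$ without change of notation. We write $d$ both for the Riemannian distance and for the Sasaki distance. On each unit tangent sphere, $d(v,w)$ is uniformly comparable to $|v-w|$.

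For $v\in T^1\tM$, let $v^-,v^+\in\partial\tM$ be the endpoints of its geodesic. For $x\in\tM$ and $\eta\in\partial\tM$, let $v_{x,\eta}$ be the unit vector at $x$ pointing to $\eta$, and put $\phi^\eta_t(x)=\pi g^tv_{x,\eta}$. The Busemann function $b_\eta$ is convex and $C^2$, with $\nabla b_\eta(x)=-v_{x,\eta}$. Define symmetric operators on $v^\perp$ by
\[
 U^s(v)=\nabla^2b_{v^+}|_{v^\perp},\qquad U^u(v)=U^s(-v).
\]
They are continuous in $v$. Fix $a>0$ such that the curvature is at least $-a^2$, and put $A=1+a$. Then $0\le U^s,U^u\le a$. Since the distance between asymptotic rays does not increase, we have
\begin{equation}\label{asymptotic}
 d(g^tv_{x,\eta},g^tv_{y,\eta})\le A\,d(\phi_t^\eta x,\phi^\eta_ty)\le A\,d(x,y)\qquad(t\ge0).
\end{equation}

Stable and unstable orthogonal Jacobi fields satisfy $J'=-U^sJ$ and $J'=U^uJ$, respectively. Thus the stable and unstable bundles $F^s$ and $F^u$ are the graphs of $-U^s$ and $U^u$. With $R=R(\cdot,v)v\le0$, along every orbit we have
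\begin{equation}\label{riccati}
 (U^u)'=-(U^u)^2-R,\qquad (U^s)'=(U^s)^2+R.
\end{equation}
Set
\[
 \psi^u=\tr U^u,\qquad\psi^s=\tr U^s,\qquad D=\det(U^u+U^s).
\]
The kernel of $U^u+U^s$ corresponds to the parallel orthogonal Jacobi fields, so $\cH=\{D=0\}$. This set is closed, and invariant under the flow and under $v\mapsto-v$. In rank one, $\cR$ is dense and contains closed orbits, all of which are hyperbolic.

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}
\item On $\cR$, the derivative of $\log D$ along the flow is $\psi^s-\psi^u$.
\item If $U^s(g^tv)\ge\kappa>0$ for some $t\ge0$, then $U^s(v)\ge(t+\kappa^{-1})^{-1}$.
\item Along a regular closed orbit, $U^s$ and $U^u$ are positive definite.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $W=U^u+U^s$ and $Z=U^s-U^u$. By \eqref{riccati},
\[
 W'=(U^s)^2-(U^u)^2=\tfrac12(WZ+ZW).
\]
Hence $(\log\det W)'=\tr(W^{-1}W')=\tr Z$.

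(2) The operator $V(s)=U^s(g^{t-s}v)$ satisfies $V'\ge-V^2$. Compare it with the scalar solution $(s+\kappa^{-1})^{-1}$ of $V'=-V^2$.

(3) Suppose that $U^s(v)e=0$ with $e\neq0$ and $v$ periodic. Let $J$ be the stable Jacobi field with $J(0)=e$. The function $|J|^2$ is convex, bounded on $[0,\infty)$, and has derivative zero at $0$, so it is constant on $[0,\infty)$. Since $(|J|^2)''\ge2|J'|^2$, the field $J$ is parallel there. Translating by multiples of the period and passing to a limit, we get $v\in\cH$. For $U^u$, reverse the orbit.
\end{proof}

\begin{lemma}\label{lem:contraction}
Let $y_1,y_2$ lie on one horosphere centered at $\eta$, with $d(y_1,y_2)\le1$. Let $k\ge0$ be a measurable function such that $U^s(g^tv_{y,\eta})\ge k(t)$ for all $t\ge0$ and all $y$ in the geodesic segment $[y_1,y_2]$. Then, for $t\ge1$,
\[
 d(\phi_t^\eta y_1,\phi_t^\eta y_2)\le d(y_1,y_2)\exp\Big(-\int_0^{t-1}k\Big).
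\]
\end{lemma}

\begin{proof}
Let $\sigma$ parametrize $[y_1,y_2]$ by arclength and put $\vartheta(s)=b_\eta(\sigma(s))-b_\eta(y_1)\in[-1,0]$. The curve $s\mapsto\phi^\eta_{t+\vartheta(s)}(\sigma(s))$ joins the two points to be compared. Its velocity is $J(t+\vartheta(s))$, where $J$ is the stable Jacobi field whose initial value is the component of $\sigma'(s)$ orthogonal to $\nabla b_\eta$. Now use $|J|'\le-k|J|$ and $|J(0)|\le1$.
\end{proof}

There is no local product structure near $\cH$. The next lemma is a quantitative substitute.

\begin{lemma}\label{lem:joining}
Let $\eta$ be an endpoint of a lift of a regular closed geodesic. Suppose that $U^s(v_{y,\eta})\ge\lambda>0$ for all $y\in B(x,\rho)$, and that $\xi\in\partial\tM$ satisfies
\[
 |v_{x,\xi}+v_{x,\eta}|\le\varepsilon<\min\{1/2,\lambda\rho/2\}.
\]
Then there is $z\in T^1\tM$ with $z^-=\xi$, $z^+=\eta$ and $d(\pi z,x)\le2\varepsilon/\lambda$.
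\end{lemma}

\begin{proof}
We have $\xi\neq\eta$, and an endpoint of a rank one axis is joined by a geodesic to every other boundary point \cite[Lemma III.3.3]{Bal}. Take a geodesic from $\xi$ to $\eta$, and let $\sigma\colon[0,\ell]\to\tM$ be the shortest segment from $x$ to it. We may assume $\ell>0$.

The convex functions $b_\xi\circ\sigma$ and $b_\eta\circ\sigma$ have derivative zero at $\ell$, so both derivatives are nonpositive on $[0,\ell]$. At $0$ their sum is at least $-\varepsilon$. Therefore $-\varepsilon\le(b_\eta\circ\sigma)'\le0$ on $[0,\ell]$. In particular, the component of $\sigma'$ orthogonal to $\nabla b_\eta$ has squared norm at least $1/2$. This gives $(b_\eta\circ\sigma)''\ge\lambda/2$ on $[0,\min\{\ell,\rho\}]$. Integrating, we find $\min\{\ell,\rho\}\le2\varepsilon/\lambda<\rho$.
\end{proof}

\subsection{Lyapunov exponents and the potential $\varphi^{(u)}$}

The geometric potential is $\varphi^{(u)}(v)=-\frac{d}{dt}\big|_{t=0}\log\Jac(dg^t|_{F^u_v})$. It differs from $-\psi^u$ by the derivative along the flow of the continuous function $\frac12\log\det(I+(U^u)^2)$. For every $\nu\in\cM$ we thus have
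\[
 \chi^+(\nu)=\int\psi^u\,d\nu=-\int\varphi^{(u)}\,d\nu.
\]
Ruelle's inequality gives $h(\nu)\le\chi^+(\nu)$, and Pesin's formula gives equality when $\nu$ is absolutely continuous with respect to $m$. Hence $P(\varphi^{(u)})=0$. In rank one, $\tm$ is an equilibrium state of $\varphi^{(u)}$. It has full support, and it is ergodic \cite{Pes,BB}.

We need two moduli of continuity, which both come from one estimate. The bundle over $T^1M$ with fiber $v^\perp$ has a smooth metric connection, obtained by projecting the Levi-Civita connection. Along orbits it gives the usual parallel transport. For nearby vectors $v,w$, we identify $v^\perp$ with $w^\perp$ by transport along the shortest path from $v$ to $w$.

\begin{lemma}\label{lem:riccati}
There are $r_0,C>0$ with the following property. If $\tau\ge1$, $r\le r_0$ and $d(g^tv,g^tw)\le r$ for $-\tau\le t\le0$, then
\[
 \|U^u(v)-U^u(w)\|\le2/\tau+Cr\tau^2.
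\]
The same bound holds for $U^s$ if the hypothesis holds for $0\le t\le\tau$.
\end{lemma}

\begin{proof}
We treat $U^u$; the other case is symmetric. Choose parallel frames along the two orbits that match at time $0$. In these frames, denote the curvature operators by $R_1,R_2$ and the unstable operators by $U_1,U_2$. The shortest paths from $g^tv$ to $g^tw$, for $t\in[-\tau,0]$, fill a rectangle of area $O(r\tau)$. The connection has bounded curvature, so the two frames match up to $O(r\tau)$ at each such time. Since $R$ is smooth, $\|R_1-R_2\|=O(r\tau)$ on $[-\tau,0]$.

Let $V_i$ solve $V_i'=-V_i^2-R_i$ with $V_i(-\tau)=0$. By Riccati comparison, $0\le V_i\le U_i$. The difference $Z=U_i-V_i$ satisfies $Z'=-Z^2-ZV_i-V_iZ$. Its largest eigenvalue $\lambda$ therefore satisfies $\lambda'\le-\lambda^2$ almost everywhere, and so $\|U_i(0)-V_i(0)\|\le1/\tau$.

Now put $Y=V_1-V_2$ and $V=V_1+V_2\ge0$. Then $Y(-\tau)=0$ and
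\[
 Y'=-\tfrac12(VY+YV)-(R_1-R_2).
\]
Since $\tr(VY^2)\ge0$, the Hilbert--Schmidt norm satisfies $|Y|'\le|R_1-R_2|$. Hence $|Y(0)|=O(r\tau^2)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:moduli}
There is $C>0$ such that the following hold in $T^1\tM$.
\begin{enumerate}
\item If $v^+=w^+$, then $|\psi^s(v)-\psi^s(w)|\le C\,d(v,w)^{1/3}$. If $v^-=w^-$, the same bound holds for $\psi^u$.
\item If $v\in\cH$ and $d(v,w)\le r\le1/2$, then $D(w)\le C/|\log r|$.
\end{enumerate}
\end{lemma}

\begin{proof}
All the functions involved are bounded, so we may assume that $d(v,w)$ and $r$ are small. For (1), use \eqref{asymptotic} and Lemma~\ref{lem:riccati} with $\tau=d(v,w)^{-1/3}$.

For (2), choose $L>0$ such that $g^t$ is $e^{L|t|}$-Lipschitz, and put $\tau=|\log r|/(2L)$. The two orbits stay $\sqrt r$-close for $|t|\le\tau$. By Lemma~\ref{lem:riccati}, the operator $(U^u+U^s)(w)$ is within $O(1/|\log r|)$ of $(U^u+U^s)(v)$, which has a kernel. Thus one of its eigenvalues is $O(1/|\log r|)$, and the others are at most $2a$.
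\end{proof}

\section{Pressure and equilibrium states}\label{sec:pressure}

In this section and the next, $M$ has rank one. The entropy map is upper semicontinuous \cite{New}. Hence every continuous potential has an equilibrium state on every nonempty compact invariant set. We write $\varphi^t(v)=\int_0^t\varphi(g^sv)\,ds$ and
\[
 B_t(v,\rho)=\{w:d(g^sv,g^sw)\le\rho\text{ for }0\le s\le t\}.
\]
The invariant probability measure on a closed orbit $\beta$ is denoted by $\widehat\nu_\beta$.

\subsection{Gibbs bounds}

We use the following known result.

\begin{theorem}[\cite{BCFT,CT}]\label{thm:gibbs}
Let $\varphi$ be H\"older continuous or a multiple of $\varphi^{(u)}$, and assume \eqref{gap}. Then $\varphi$ has a unique equilibrium state $\mu_\varphi$, which is ergodic and satisfies $\mu_\varphi(\cR)=1$. Moreover:
\begin{enumerate}
\item[(a)] For every $\varepsilon>0$ there are $\rho,Q>0$ such that, for all $v$ and all $t\geq0$,
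\[
 \mu_\varphi(B_t(v,\rho))\le Q\,e^{\varphi^t(v)-tP(\varphi)+\varepsilon t}.
\]
\item[(b)] For every regular periodic vector $v$ and every $\rho>0$ there is $Q'>0$ such that, for all large $t$,
\[
 \mu_\varphi(B_t(v,\rho))\ge Q'e^{\varphi^t(v)-tP(\varphi)}.
\]
\end{enumerate}
\end{theorem}

The first assertion is \cite[Theorem A]{BCFT}. It is proved there by checking the hypotheses of \cite{CT} at all small scales. Item (a) is the upper Gibbs bound \cite[Proposition 4.21]{CT}, combined with the uniform continuity of $\varphi$. Item (b) is the lower Gibbs bound on good orbit segments \cite[Lemma 4.16]{CT}. It applies because the good segments of \cite{BCFT} include all those along which $U^s$ and $U^u$ exceed a threshold that can be taken arbitrarily small. By Lemma~\ref{lem:basic}(3), this covers any given regular closed orbit.

The zero potential always satisfies \eqref{gap} \cite{Kni,BCFT}.

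\subsection{Periodic data}

\begin{lemma}\label{lem:periodic}
Let $\varphi$ be as in Theorem~\ref{thm:gibbs}, and let $v$ lie on a regular closed orbit $\beta$. Then
\begin{equation}\label{decay}
 \lim_{\rho\to0}\limsup_{t\to\infty}\frac1t\log\mu_\varphi(B_t(v,\rho))=\int\varphi\,d\widehat\nu_\beta-P(\varphi).
\end{equation}
If $\mu_\varphi=\tm$, then $\int(\psi^u+\varphi-P(\varphi))\,d\widehat\nu_\beta=0$.
\end{lemma}

\begin{proof}
Equation \eqref{decay} follows from (a) and (b). For small $\rho$, the Bowen balls $B_t(v,\rho)$ lie in the open set $\cR$. By the volume lemma \cite[Lemma 4.2]{BR} for the hyperbolic orbit $\beta$, their volume is comparable to $e^{-t\chi^+(\beta)}$. So if $\mu_\varphi=\tm$, the left side of \eqref{decay} equals $-\int\psi^u\,d\widehat\nu_\beta$.
\end{proof}

\subsection{Large deviations}

The following consequence of the upper Gibbs bound is standard. We include its short proof.

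\begin{lemma}\label{lem:ld}
Let $\varphi$ be as in Theorem~\ref{thm:gibbs}, and let $O$ be an open set with $\mu_\varphi(O)>0$. There are $\alpha,c_1>0$ such that, for large $T$, the set of vectors that spend time at most $\alpha T$ in $O$ during $[0,T]$ has $\mu_\varphi$-measure at most $e^{-c_1T}$.
\end{lemma}

\begin{proof}
We may assume $P(\varphi)=0$. Let $f$ be continuous. Cover $T^1M$ by the Bowen balls centered on a maximal $(\rho,T)$-separated set. Applying (a) with $\varepsilon$ and $\rho$ arbitrarily small, we get
\begin{equation}\label{moment}
 \limsup_{T\to\infty}\frac1T\log\int e^{f^T}d\mu_\varphi\le P(\varphi+f).
\end{equation}
Choose a continuous $u$ with $0\le u\le1_O$ and $2\alpha:=\int u\,d\mu_\varphi>0$. Let $\nu_s$ be an equilibrium state of $\varphi-su$. By upper semicontinuity and uniqueness, $\nu_s\to\mu_\varphi$ as $s\to0$. So for some small $s>0$,
\[
 P(\varphi-su)\le-s\int u\,d\nu_s\le-\tfrac32\alpha s.
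\]
The set in question is contained in $\{u^T\le\alpha T\}$, whose measure is at most $e^{\alpha sT}\int e^{-su^T}d\mu_\varphi$. By \eqref{moment}, we may take $c_1=\alpha s/4$.
\end{proof}

\section{Homoclinic orbits near the higher rank set}\label{sec:homoclinic}

Until the end of Section~\ref{sec:cross}, we argue by contradiction and assume:
\begin{equation}\label{standing}
 \cH\ne\emptyset,\quad\text{and }\tm=\mu_\varphi\text{ for a H\"older potential }\varphi\text{ satisfying \eqref{gap}.}
\end{equation}
We normalize $\varphi$ so that $P(\varphi)=0$.

Fix a regular closed orbit $\beta$, and let $-\beta$ be the reversed orbit. By Lemma~\ref{lem:basic}(3), there are $\kappa>0$ and $\delta\in(0,1/2)$ such that
\begin{equation}\label{neighborhood}
 U^s\ge\kappa\quad\text{on the closed $4A\delta$-neighborhood of }\beta\cup(-\beta).
\end{equation}
Let $\cE(\beta)\subset\partial\tM$ be the set of forward endpoints of the lifts of $\beta$. Then $\cE(-\beta)$ is the set of their backward endpoints.

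We call $\eta\in\partial\tM$ \emph{$T$-good at $x$} if
\[
 U^s(g^tv_{y,\eta})\ge\kappa\quad\text{for all }y\in B(x,\delta)\text{ and all }t\ge T.
\]
A $T$-good point is $S$-good for every $S\ge T$. By Lemma~\ref{lem:basic}(2), it satisfies
\begin{equation}\label{goodbound}
 U^s(v_{y,\eta})\ge(T+\kappa^{-1})^{-1}\quad\text{for all }y\in B(x,\delta).
\end{equation}

\subsection{Exponential approximation of a higher rank vector}

\begin{lemma}\label{lem:density}
There are a higher rank vector $v\in T^1\tM$, with footpoint $x$, and a constant $c>0$ with the following property. For every large $T$ there are points $\eta\in\cE(\beta)$ and $\xi\in\cE(-\beta)$, both $T$-good at $x$, such that
\[
 d(v_{x,\eta},v)\le e^{-cT},\qquad d(v_{x,\xi},-v)\le e^{-cT}.
\]
\end{lemma}

\begin{proof}
\emph{Choice of $v$.} Take any $v_0\in\cR$ and let $v$ be a point of $\cH$ nearest to $v_0$. For small $r$, consider the point at distance $r/2$ from $v$ on a shortest path to $v_0$. The open ball of radius $r/2$ around it lies in $\cR\cap B(v,r)$. Hence, for some $c_0>0$ and all small $r$,
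\begin{equation}\label{interior}
 \tm(B(v,r))\ge c_0r^{2n-1}.
\end{equation}
The flip is an isometry preserving $\tm$, so \eqref{interior} also holds at $-v$. It is therefore enough to construct $\eta$: the same construction applied to $-v$ and $-\beta$ gives $\xi$. We lift $v$ to $T^1\tM$.

\emph{Choice of a target.} Fix $p\in\beta$ and a small open ball $O\subset B(p,\delta)$ around $p$. Let $w\in T^1\tM$ project to $O$, and let $q$ be the nearby lift of $p$. By \eqref{asymptotic} and \eqref{neighborhood}, we have $U^s(v_{y,q^+})\ge\kappa$ for all $y\in B(\pi w,\delta)$. Also, $|v_{\pi w,w^-}+v_{\pi w,q^+}|$ is as small as we wish if $O$ is small. By Lemma~\ref{lem:joining}, there is a geodesic from $w^-$ to $q^+$ passing within $\delta/2$ of $\pi w$. Sliding along it, we obtain a vector $w'$ with
\begin{equation}\label{bracket}
 (w')^-=w^-,\quad(w')^+=q^+,\quad b_{w^-}(\pi w')=b_{w^-}(\pi w),\quad d(\pi w',\pi w)\le\delta.
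\end{equation}

\emph{Construction of $\eta$.} Let $\alpha,c_1$ be given by Lemma~\ref{lem:ld} for $O$, and put $c_2=c_1/(2n)$. By \eqref{interior}, for large $T$ the ball $B(v,e^{-c_2T})$ has measure greater than $e^{-c_1T}$. It thus contains a vector $u$ that spends time more than $\alpha T$ in $O$ during $[0,T]$. Choose $t\in[1,T]$ such that $w=g^tu$ lies in $O$ and the orbit of $u$ spends time at least $\alpha T-2$ in $O$ during $[1,t]$. Take $q$ and $w'$ as in \eqref{bracket}, and put
\[
 u'=g^{-t}w',\qquad\eta=q^+=(u')^+\in\cE(\beta).
\]

Let $y\in[\pi w,\pi w']$ and $s\geq 0$. By \eqref{asymptotic}, the vector $g^sv_{y,w^-}$ is within $A\delta$ of $-g^{-s}w$. Whenever $g^{-s}w\in O$, it therefore lies in the neighborhood \eqref{neighborhood}. We apply Lemma~\ref{lem:contraction} at the boundary point $w^-$, with $k(s)=\kappa\,1_O(g^{-s}w)$. Together with \eqref{asymptotic}, this gives
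\[
 d(u',u)\le A\delta\,e^{-\kappa(\alpha T-2)}.
\]
Moreover, $d(v_{x,\eta},u')\le A\,d(x,\pi u')\le A\,d(v,u')$. It follows that $d(v_{x,\eta},v)\le e^{-cT}$ for large $T$, where $c=\frac12\min\{c_2,\kappa\alpha\}$.

Finally, let $y\in B(x,\delta)$. For large $T$ we have $d(y,\pi u')\le2\delta$, and so
\[
 d(\phi^\eta_ty,\pi q)\le d(y,\pi u')+d(\pi w',\pi q)\le4\delta.
\]
By \eqref{asymptotic}, $g^sv_{y,\eta}$ is within $4A\delta$ of $g^{s-t}q$ for all $s\ge t$. Since $t\le T$, \eqref{neighborhood} shows that $\eta$ is $T$-good at $x$.
\end{proof}

\subsection{Separating past and future}

Put $f^u=\psi^u+\varphi$ and $f^s=\psi^s+\varphi$. By Lemma~\ref{lem:moduli}(1), there are $C>0$ and $\theta\in(0,1/3]$ such that
\begin{equation}\label{leafholder}
\begin{aligned}
 |f^s(z)-f^s(z')|&\le C\,d(z,z')^\theta&&\text{if }z^+=(z')^+,\\
 |f^u(z)-f^u(z')|&\le C\,d(z,z')^\theta&&\text{if }z^-=(z')^-.
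\end{aligned}
\end{equation}
These constants are uniform on $T^1\tM$, including near $\cH$.

\begin{lemma}\label{lem:livsic}
Consider finitely many vectors $z\in T^1\tM$ with $z^-\in\cE(-\beta)$ and $z^+\in\cE(\beta)$. Let $\Lambda\subset T^1M$ be the union of $\beta$ and the projections of their orbits. Then $\Lambda$ is a compact subset of $\cR$. There are continuous functions $F^u,F^s\colon\Lambda\to\bR$, whose derivatives along the flow are $f^u$ and $f^s$, such that
\[
 \log D=F^s-F^u\quad\text{on }\Lambda.
\]
\end{lemma}

\begin{proof}
A geodesic asymptotic to a lift of $\beta$ converges to that lift. Otherwise, translating along the lift and taking a limit would produce a flat strip along it. Thus each orbit under consideration is homoclinic to $\beta$, and $\Lambda$ is compact. Since $\cH$ is closed, invariant and disjoint from $\beta$, we have $\Lambda\subset\cR$. In particular $F^s_z\cap F^u_z=0$, so the homoclinic orbits are transverse.

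By the Birkhoff--Smale theorem, $\beta$ and any one of these orbits lie in a common basic set, that is, a transitive locally maximal hyperbolic set. On a basic set the unstable bundle is H\"older continuous, and hence so is $f^u$. The closed orbits in a basic set are hyperbolic, hence regular, so $f^u$ has zero integral over each of them by Lemma~\ref{lem:periodic}. The Liv\v{s}ic theorem then gives a continuous function on the basic set whose derivative along the flow is $f^u$. (See \cite{FH} for these three classical facts on hyperbolic sets.)

Normalize these functions to vanish at a fixed point of $\beta$. They then agree on $\beta$. Choosing one of them on each homoclinic orbit defines a continuous function $F^u$ on $\Lambda$. Put $F^s=F^u+\log D$. By Lemma~\ref{lem:basic}(1), its derivative along the flow is $f^s$.
\end{proof}

We have no control on the basic sets in this proof, nor on the size of $F^u$ and $F^s$. The next bound is nevertheless uniform.

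\begin{lemma}\label{lem:distortion}
There is $C>0$, independent of $\Lambda$, with the following property. Let $S\ge1$ and $r\le\delta/3$. Let $z,z'\in T^1\tM$ project to $\Lambda$ and have footpoints in $B(x,r)$. If $z^+=(z')^+$ is $S$-good at $x$, then
\[
 |F^s(z)-F^s(z')|\le CSr^\theta.
\]
If $z^-=(z')^-$ is $S$-good at $x$, the same bound holds for $F^u$.
\end{lemma}

\begin{proof}
We treat $F^s$; the case of $F^u$ follows by reversing time. Choose $s$ with $|s|\le2r$ such that $z''=g^sz'$ and $z$ are based on the same horosphere centered at $z^+$. Then $|F^s(z'')-F^s(z')|\le2r\|f^s\|_\infty$.

The segment $[\pi z,\pi z'']$ lies in $B(x,\delta)$ and has length at most $4r<1$. Lemma~\ref{lem:contraction} with $k=\kappa1_{[S,\infty)}$, together with \eqref{asymptotic}, gives
\[
 d(g^tz,g^tz'')\le4Ar\min\{1,e^{-\kappa(t-S-1)}\}\qquad(t\ge0).
\]
As $F^s$ is uniformly continuous on $\Lambda$, the difference $F^s(g^tz)-F^s(g^tz'')$ tends to $0$. Therefore
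\[
 F^s(z)-F^s(z'')=-\int_0^\infty\big(f^s(g^tz)-f^s(g^tz'')\big)\,dt.
\]
By \eqref{leafholder}, this integral is $O(Sr^\theta)$.
\end{proof}

\subsection{A cross ratio}\label{sec:cross}

Let $v$, $x$ and $c$ be as in Lemma~\ref{lem:density}. Below, $C$ denotes constants that do not depend on $T$. Take $T$ large and put
\[
 S=T^{2n}.
\]
Apply Lemma~\ref{lem:density} with time $S$ to obtain $\xi_1,\eta_1$, and with time $T$ to obtain $\xi_2,\eta_2$. All four points are $S$-good at $x$, and
\[
 |v_{x,\xi_i}+v_{x,\eta_j}|\le Ce^{-cT}\quad(i,j\in\{1,2\}),\qquad|v_{x,\xi_1}+v_{x,\eta_1}|\le Ce^{-cS}.
\]
By \eqref{goodbound}, Lemma~\ref{lem:joining} applies with $\rho=\delta$ and $\lambda=(S+\kappa^{-1})^{-1}$, since $Se^{-cT}\to0$. It gives vectors $z_{ij}$ with $z_{ij}^-=\xi_i$ and $z_{ij}^+=\eta_j$. Using \eqref{asymptotic} to compare $z_{ij}$ with $v_{x,\eta_j}$, we have
\begin{equation}\label{closeness}
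 d(z_{ij},v)\le r:=CSe^{-cT},\qquad d(z_{11},v)\le CSe^{-cS}\le e^{-cS/2}.
\end{equation}
By Lemma~\ref{lem:livsic} these vectors are regular. We estimate
\[
 \Theta=\frac{D(z_{11})\,D(z_{22})}{D(z_{12})\,D(z_{21})}
\]
in two ways.

First, apply Lemma~\ref{lem:livsic} to the four vectors. It gives
\begin{align*}
 \log\Theta={}&\big[F^s(z_{11})-F^s(z_{21})\big]+\big[F^s(z_{22})-F^s(z_{12})\big]\\
 &-\big[F^u(z_{11})-F^u(z_{12})\big]-\big[F^u(z_{22})-F^u(z_{21})\big].
\end{align*}
The two vectors in each of the first two brackets share their forward endpoint. Those in each of the last two share their backward endpoint. By Lemma~\ref{lem:distortion} and \eqref{closeness},
\begin{equation}\label{first}
 |\log\Theta|\le CS\big(Se^{-cT}\big)^\theta\longrightarrow0\qquad(T\to\infty).
\end{equation}

Second, Lemma~\ref{lem:moduli}(2) and \eqref{closeness} give $D(z_{11})\le C/S$, while $D(z_{22})\le(2a)^{n-1}$. The points $\eta_2$ and $\xi_2$ are $T$-good at $x$. By \eqref{goodbound}, both $U^s(z_{12})$ and $U^u(z_{21})=U^s(-z_{21})$ are therefore at least $(T+\kappa^{-1})^{-1}$. Since $U^s,U^u\ge0$, we get
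\[
 D(z_{12}),\ D(z_{21})\ge(T+\kappa^{-1})^{-(n-1)}.
\]
Consequently
\[
 \Theta\le C\,T^{2n-2}/S=C\,T^{-2}\longrightarrow0.
\]
This contradicts \eqref{first}. Hence \eqref{standing} is impossible.

\subsection{Proof of Theorem~\ref{thm:main}}

If the flow is Anosov, then $\varphi^{(u)}$ is H\"older continuous and its unique equilibrium state is $m=\tm$ \cite{BR}. So (i) implies (ii).

Let $\varphi$ be as in (ii). If \eqref{gap} failed, an equilibrium state of $\varphi$ on $\cH$ would be a second equilibrium state on $T^1M$. So (ii) implies (iii).

Let $\varphi$ be as in (iii). Since $\mu_\varphi(\cR)=1$, the measure $\mu_\varphi$ is not singular with respect to $\tm$. Both measures are ergodic, so they are equal. As \eqref{standing} is impossible, $\cH=\emptyset$ and the flow is Anosov. \qed

\section{Entropy rigidity}\label{sec:rigidity}

\subsection{Proof of Theorem~\ref{thm:entropy}}

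Suppose that $M$ has rank one and $\cH\neq\emptyset$. Theorem~\ref{thm:main}, applied to the zero potential, shows that $\mu_0$ is singular with respect to $m$. Since $\mu_0$ is the only measure of maximal entropy, $h(m)<h_{top}$.

It remains to show that $h(m)<h_{top}$ when $\cR=\emptyset$ and $M$ is not flat. By Pesin's formula, it suffices to find an invariant set of positive Liouville measure on which the average of $\psi^u$ exceeds $\int\psi^u\,dm$. By the rank rigidity theorem of Ballmann and Burns--Spatzier (see \cite{Bal,BS}), there are two cases.

In the first case, $\tM$ is a symmetric space of noncompact type and of rank at least two. Then $\psi^u(v)$ is the sum of the positive roots, with multiplicities, evaluated at the unit vector of the closed Weyl chamber determined by $v$. This function is continuous, flow-invariant and not constant, which gives the required set.

In the second case, $\tM$ is reducible. Passing to a finite cover does not change the two entropies, so we may assume that $\pi_1(M)$ preserves a splitting $\tM=X_1\times X_2$. Write $v=(\cos\omega\,v_1,\sin\omega\,v_2)$ with unit vectors $v_1,v_2$. The angle $\omega\in[0,\pi/2]$ is flow-invariant. Under $m$, its distribution has full support, and it is independent of the footpoint and of $(v_1,v_2)$. The Busemann functions of a product are the corresponding linear combinations of those of the factors, so
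\[
 \psi^u(v)=\cos\omega\,\psi^u_1(v_1)+\sin\omega\,\psi^u_2(v_2).
\]
The conditional mean of $\psi^u$ given $\omega$ is thus $a_1\cos\omega+a_2\sin\omega$, with $a_1,a_2\ge0$. If $a_1=a_2=0$, then $U^u\equiv0$, and $M$ is flat by \eqref{riccati}. Otherwise this mean is not constant, which again gives the required set. \qed

\begin{proof}[Proof of Corollary~\ref{cor:katok}]
If $\pi_1(M)$ is not Gromov hyperbolic, then $\tM$ contains a flat plane, so the flow is not Anosov. Both entropies vanish for a flat metric. This gives (1). In (2), the flow is Anosov by Theorem~\ref{thm:entropy}. The case $n=2$ is excluded by \cite{Kat}, and the case of strictly negative curvature with $n\geq3$ by \cite{OAI}.
\end{proof}

\subsection{Examples and remarks}

\begin{example}
The fundamental groups of Gromov's graph manifolds, described in \cite{Kni,GS}, contain $\mathbb Z^2$ and are not virtually abelian. By Corollary~\ref{cor:katok}, \emph{every} nonpositively curved metric on such a manifold satisfies $h(m)<h_{top}$. The same holds for doubles of truncated cusped hyperbolic manifolds of dimension at least three.
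\end{example}

\begin{remark}\label{rem:sharp}
Both conditions on the potential in Theorem~\ref{thm:main}(iii) are needed. On a real-analytic rank one surface, $\varphi^{(u)}$ is H\"older continuous \cite{GW} and has $\tm$ as an equilibrium state, even if $\cH\neq\emptyset$. In that case it has no pressure gap. On the other hand, \cite{BCFT} gives examples with $\cH\ne\emptyset$ in which the continuous potential $\varphi^{(u)}$ has a pressure gap. Theorem~\ref{thm:main} shows that, in every such example, $\varphi^{(u)}$ is not cohomologous to a H\"older function.
\end{remark}

\begin{remark}
Suppose that $M$ has rank one and $\cH\ne\emptyset$. Then, for almost every $x\in\tM$, the visual measure at $x$ is singular with respect to the Patterson--Sullivan measure. To see this, let $G$ be the set of vectors that are forward generic for $\mu_0$. We have $m(G)=0$, since otherwise $\mu_0$ would be the normalized restriction of $m$ to $G$. By \cite{Kni}, Patterson--Sullivan almost every $\eta$ is the forward endpoint of a regular recurrent vector in $G$, and every ray to $\eta$ converges to the geodesic of that vector. So $v_{x,\eta}\in G$ for all $x$, and Fubini's theorem gives the claim.
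\end{remark}

\section{Lyapunov exponents of closed geodesics}\label{sec:exponents}

Write $\mathcal P(q)=P(q\varphi^{(u)})$. This function is convex, with $\mathcal P(0)=h_{top}$ and $\mathcal P(1)=0$.

\begin{proof}[Proof of Theorem~\ref{thm:exponents}]
(1) By Theorem~\ref{thm:entropy}, $\tm\neq\mu_0$, and so $h(\tm)<h_{top}$. By Pesin's formula and Ruelle's inequality,
\[
 \chi^+(\tm)=h(\tm)<h(\mu_0)\le\chi^+(\mu_0).
\]
Every ergodic measure giving full mass to $\cR$ is a weak$*$ limit of measures on regular closed orbits. This follows by applying the closing lemma near a regular vector to a generic recurrent orbit \cite{CS,BCFT}. Since $\chi^+$ is continuous on $\cM$, it cannot be constant on regular closed orbits.

(2) The condition \eqref{gap} for $q\varphi^{(u)}$ is open in $q$ and holds at $q=0$. Suppose that $\mathcal P$ is affine on a nontrivial interval on which \eqref{gap} holds. An equilibrium state for an interior parameter is then an equilibrium state for all parameters in the interval. So there are $q\ne q'$ with $\mu_{q\varphi^{(u)}}=\mu_{q'\varphi^{(u)}}$. By \eqref{decay}, every regular closed orbit $\beta$ satisfies
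\[
 q\chi^+(\beta)+\mathcal P(q)=q'\chi^+(\beta)+\mathcal P(q').
\]
This contradicts (1).

(3) By (2), $\mathcal P$ is not affine on $[0,1]$. Hence $\mathcal P(1/2)<h_{top}/2$. Since $\mathcal P(1/2)\ge h_{top}-\chi^+(\mu_0)/2$, we get $\chi^+(\mu_0)>h_{top}$.

Choose $\varepsilon>0$ with $\mathcal P(1/2)+(h_{top}+\varepsilon)/2<h_{top}$, and let $\ell(\beta)$ denote the period of $\beta$. The number of orbits $\beta\in\Pi_\cR(T-1,T)$ with $\chi^+(\beta)\le h_{top}+\varepsilon$ is at most
\[
 e^{(h_{top}+\varepsilon)T/2}\sum_{\beta\in\Pi_\cR(T-1,T)}e^{-\ell(\beta)\chi^+(\beta)/2}.
\]
The growth rate of the sum is the regular Gurevich pressure of $\varphi^{(u)}/2$. By \cite[Theorem 1.1]{GS}, it is at most $\mathcal P(1/2)$. This completes the proof.
\end{proof}

\end{document}
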